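\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\def\AA{\mathbb{A}}
\def\KK{\mathbb{K}}
\def\FF{\mathbb{F}}
\def\cF{\mathcal{F}}
\def\cU{\mathcal{U}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cR{\mathcal{R}}
\def\hol{\mathsf{Holant}}
\def\HN{\mathsf{HolantNorm}}
\def\HA{\mathsf{HolantArg}}
\def\numP{\textsf{\#P}}
\def\hc#1{\langle #1\rangle_{\mathrm h}}
\def\ang#1{\langle #1\rangle}
\def\tr{\operatorname{tr}}
\setlist[description]{font=\normalfont\itshape}

\title{Approximating conservative holant problems\\ on arbitrary finite domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Backens and Goldberg proved that every Boolean conservative holant problem is either exactly solvable in polynomial time or \numP-hard to approximate. We extend this dichotomy to every finite domain. The functions may have any arity, take algebraic complex values, and need not be symmetric. The criterion separating the two cases is decidable. On domains with more than two elements, even exact conservative holant had previously been classified only for certain symmetric functions on small domains. The proof rests on a classification of tensor networks without invariant subspaces: such a network vanishes for a combinatorial reason, is a product of matrix traces, or can simulate perfect matchings.
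\end{abstract}

\section{Introduction}

A \emph{holant problem} is specified by a finite domain $D$ and a finite set $\cF$ of functions with arguments in $D$. An instance is a graph with a function from $\cF$ at each vertex, whose arguments are the incident edges. The task is to sum the product of these functions over all assignments of elements of $D$ to the edges. In the \emph{conservative} case, arbitrary unary functions may be added to $\cF$. The following three examples each use a single ternary function.
\begin{description}
\item[Equality:] The function is $1$ if its arguments agree and $0$ otherwise. A connected instance has at most $|D|$ non-zero terms, whatever unary functions it contains.
\item[Matrix multiplication:] The domain is $[n]\times[n]$, and the function lists the coefficients of $\tr(X_1X_2X_3)$. A unary function is a matrix, and every instance evaluates to a product of traces taken along closed curves.
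\item[Perfect matchings:] The domain is $\{0,1\}$, and the function is $1$ if exactly one argument is $1$ and $0$ otherwise. With suitable unary functions, this problem is \numP-hard even to approximate.
\end{description}
We will see that every conservative problem either can be evaluated by breaking its instances into pieces like the second example, or can simulate the third.

For counting constraint satisfaction problems, arbitrary finite domains are well understood. There is an exact dichotomy for complex weights \cite{CC}, and an approximation classification for non-negative weights in the conservative case \cite{Chen}. Progress on holant problems has mostly concerned the Boolean domain. There, Cai, Lu and Xia \cite{CLX11} classified exact conservative problems, and Liu, Meng and Wang \cite{LMW} recently classified all exact problems. Backens and Goldberg \cite{BG} introduced holant clones. They showed that, outside the tractable families of \cite{CLX11}, a conservative clone contains every Boolean function, and they deduced that approximating the norm or the argument of the holant is then \numP-hard.

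On larger domains, the conservative dichotomies known to us concern exact evaluation of symmetric functions. For $|D|=3$, Cai, Lu and Xia \cite{CLX13} treated a single ternary function, and Cai and Ihm treated sets of real functions \cite{CI25} and then sets of complex functions \cite{CI26}. For $|D|=4$, a single ternary function has been treated when it is $\{0,1\}$-valued \cite{LFC} and, by Li \cite{Li}, when it is real-valued.

The criterion of \cite{BG} does not carry over to larger domains. If we extend the perfect matching function by zero to a third domain element, the problem stays hard, but its conservative clone does not contain all functions. Instead of listing tractable sets of functions, we analyse individual instances, in which every edge may carry its own vector space.

\medskip\noindent{\bf First contribution:\quad} We classify the instances that cannot be simplified by factorising a function or by using an invariant family of subspaces. We call them \emph{irreducible networks}.

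\begin{thm}[Informal statement of Theorem~\ref{thm:structure}]
An irreducible network over an algebraically closed field has a block structure that forces its value to be zero, or consists of trace forms, or realises a weighted perfect matching function as a limit of tree-shaped gadgets.
\end{thm}

\noindent{\bf Second contribution:\quad} We call $\cF$ \emph{wild} if its tree-shaped gadgets behave as in the last alternative, and \emph{tame} otherwise (Definition~\ref{dfn:wild}). We show that wildness is decidable (Proposition~\ref{prop:decidable}). If $\cF$ is wild, then the closure of its conservative clone contains a copy of every Boolean function on some two-dimensional subspace (Lemma~\ref{lem:universal}). This is what remains of universality on larger domains.

\medskip\noindent{\bf Third contribution:\quad} Our main result is the following dichotomy.

\begin{thm}[Informal statement of Theorem~\ref{thm:main}]
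Let $\cF$ be a finite set of algebraic complex-valued functions on any finite domain.
\begin{itemize}
\item If $\cF$ is tame, then the holant can be computed exactly in polynomial time, after adding any finite set of unary functions.
\item If $\cF$ is wild, then, after adding a suitable finite set of unary functions, it is \numP-hard to approximate the norm of the holant within any constant factor, or its argument within any constant less than $\pi/2$.
\end{itemize}
\end{thm}

For $|D|=2$ this is the dichotomy of \cite{BG}, with a different description of the dividing line. The Boolean universality theorem of \cite{BG} is an ingredient of our hardness proof. Unlike the results for small domains, our criterion is not an explicit list of normal forms.

\section{Preliminaries}

We write $\AA$ for the algebraic complex numbers and $\KK$ for an algebraically closed field of any characteristic. All vector spaces are finite-dimensional. The words ``closed'', ``dense'' and ``generic'' refer to the Zariski topology unless we say otherwise.

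\subsection{Holant problems and holant clones}

We identify a function $D^k\to\KK$ with a tensor in $(\KK^D)^{\otimes k}$ and, using the dot product, with a multilinear form on $\KK^D$. The set of unary functions is $\cU$. A \emph{signature grid} $\Omega$ over $\cF$ is a multigraph with a function $f_v\in\cF$ at each vertex $v$, whose arguments are matched with the edge ends $E(v)$ at $v$. Its holant is
\[
 Z_\Omega=\sum_{\sigma\colon E\to D}\ \prod_v f_v(\sigma|_{E(v)}).
\]
Allowing dangling edges gives a \emph{gadget}, which realises a function of those edges. The \emph{holant clone} $\hc{\cF}$ is the set of functions realised by gadgets over $\cF$. Note that $\hc{\cU}$ contains all constants. For a finite set $\cF$ of $\AA$-valued functions we consider the following problems from \cite{BG}. Each takes a signature grid $\Omega$ over $\cF$ as input.
\begin{description}[noitemsep]
\item[$\hol(\cF)$:] Output $Z_\Omega$.
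\item[$\HN(\cF;\kappa)$:] Output a rational $\hat N$ with $\hat N/\kappa\le|Z_\Omega|\le\kappa\hat N$.
\item[$\HA(\cF;\rho)$:] Output a rational within $\rho$ of some argument of $Z_\Omega$.
\end{description}
In the last two problems, any output is allowed if $Z_\Omega=0$.

\subsection{Prime forms}

A non-zero multilinear form in at least one vector variable is \emph{prime} if it is not a product of two forms in disjoint non-empty sets of variables. Factors of a multihomogeneous polynomial are multihomogeneous, so a form is prime exactly when it is an irreducible polynomial. A form is \emph{concise} if it never vanishes identically when one argument is fixed to a non-zero vector. Part (a) of the next lemma is a generic version of a theorem from quantum theory \cite{PR,GG}, which Backens \cite{Bac} introduced to the study of holant problems.

\begin{lem}\label{lem:prime}\leavevmode
\begin{enumerate}[label=(\alph*),noitemsep]
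\item A prime form stays prime when some, but not all, of its variables are given generic values.
\item A non-zero multilinear map whose values are product vectors in $V'\otimes V''$ equals $\Psi'\otimes\Psi''$ for multilinear maps $\Psi',\Psi''$ in disjoint variables.
\item Let $f$ be a concise form on $V_1\times\dots\times V_d$, and let $\Psi_1,\dots,\Psi_d$ be multilinear maps in disjoint variables whose images span these spaces. If $f(\Psi_1,\dots,\Psi_d)=G'G''$, then there are decompositions $V_i=V_i'\otimes V_i''$, $f=f'\otimes f''$ and $\Psi_i=\Psi_i'\otimes\Psi_i''$, where $\Psi_i'$ uses only variables of $G'$ and $\Psi_i''$ only variables of $G''$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Factorising across a given bipartition of the remaining variables is a closed condition, namely that a matrix has rank at most one. If it holds for all values of the specialised variables, then the form factorises over their function field. By Gauss's lemma it is then not prime.

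(b) Regard the map as a form with two additional covector variables. By (a), these lie in different prime factors.

(c) Let $T_i=T_i'\otimes T_i''$ be the tensor product of the variable spaces of $\Psi_i$, divided according to $G'$ and $G''$. View $G'G''$ as a linear map from $T_i$ to forms in the other variables. By the hypotheses, this map has the same kernel as the surjection $\Psi_i\colon T_i\to V_i$. It is the tensor product of the corresponding maps for $G'$ and $G''$. Take $V_i'$ and $V_i''$ to be their images, and $f',f''$ to be the forms induced by $G',G''$.
\end{proof}

\subsection{Known results that we will use}

The first result is the case of one prime ternary function in the universality theorem of \cite[Section~5.4]{BG}, combined with the description of the exceptional clones at the start of Section~5 of that paper.

\begin{thm}[Backens and Goldberg]\label{thm:BG}
Let $f\colon\{0,1\}^3\to\AA$ be prime. Then $\hc{f,\cU}$ contains every function $\{0,1\}^k\to\AA$, unless $f$ is a sum of two product tensors or
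\[
 f=\begin{pmatrix}1&1\\ \pm i&\mp i\end{pmatrix}^{\otimes3}f'
\]
for some $f'$ supported on inputs of Hamming weight at most one.
\end{thm}

\begin{thm}[{\cite[Theorems 1 and 2]{BGGS}}]\label{thm:IS}
For a graph $G$, let $Z_G=\sum_I(-1)^{|I|}$, summed over independent sets. On graphs of maximum degree at most $3$, and with arbitrary answers allowed when $Z_G=0$, it is \numP-hard to approximate $|Z_G|$ within a factor of $1.01$, and also to approximate the argument of $Z_G$ within $\pi/3$.
\end{thm}

We also use a standard fact about graphs \cite{KS}. If a connected multigraph has minimum degree at least two and is not a cycle, then there is a non-backtracking walk from any directed edge to any directed edge.

\section{Networks, matching pairs, and ideals}

\subsection{Networks and their gadgets}

A \emph{network} $\cN$ is a finite multigraph with the following data. Its half-edges are called \emph{legs}, and $\bar h$ denotes the other half of the edge containing $h$. Each leg $h$ has a vector space $V_h$, with a perfect pairing between $V_h$ and $V_{\bar h}$. Each vertex $v$ has a multilinear form $f_v$ on the spaces of its legs. Contracting all edges gives the \emph{value} $Z_\cN$. Fixing all inputs of $f_v$ except the one at $h$ gives an \emph{output} in $V_{\bar h}$. A signature grid is a network with $V_h=\KK^D$ for all $h$.

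A \emph{tree in $\cN$} is a finite tree made of copies of vertices of $\cN$, in which a copy of $h$ may be joined only to a copy of $\bar h$. The legs that are not joined are its \emph{boundary legs}. A \emph{tree gadget} is a scalar multiple of the contraction of such a tree, with arbitrary vectors placed at some boundary legs. A tensor $g$ is a \emph{limit gadget} if these vectors can be chosen as polynomials in $t$ so that the result is $t^rg+O(t^{r+1})$ for some $r\ge0$. Joining limit gadgets along a tree gives a limit gadget. We use the same terms for a set of functions $\cF$, where any two legs may be joined.

If $h\ne k$ are legs of one vertex, there is a \emph{step} from $h$ to $\bar k$. Placing vectors, called \emph{side inputs}, at the other legs of the vertex gives a linear map $V_h\to V_{\bar k}$. A \emph{walk} is a non-empty sequence of consecutive steps, and the resulting compositions are its \emph{transfer maps}. Up to scalars, these are exactly the tree gadgets with two open legs. Transposition reverses the walk. We also view a transfer map from $\bar k$ to $h$ as a tensor in $V_h\otimes V_k$.

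\subsection{Matching pairs}

We sometimes omit the symbol $\otimes$ between vectors.

\begin{dfn}\label{dfn:wild}
Let $A\subseteq V$ be a plane, that is, a two-dimensional subspace, with basis $x_0,x_1$. A \emph{matching tensor} on $A$ with \emph{ground vector} $x_0$ is a tensor
\[
 g=\alpha_0\,x_0x_0x_0+\alpha_1\,x_1x_0x_0+\alpha_2\,x_0x_1x_0+\alpha_3\,x_0x_0x_1,
 \qquad\alpha_1\alpha_2\alpha_3\ne0.
\]
It forms a \emph{matching pair} with a bilinear form $\beta$ on $V$ if $\beta$ is non-degenerate on $A$ and $\beta(x_0,x_0)\ne0$. A set of functions over $\KK$ is \emph{wild} if it has a matching pair $(g,\beta)$ on $V=\KK^D$ in which $g$ is a limit gadget and $\beta$ is a tree gadget. A network is wild if it has such a pair on some $V=V_h$. Otherwise the set or network is \emph{tame}.
\end{dfn}

The conditions on $\beta$ are open, so it is enough that $\beta$ be a limit gadget. Adding a multiple of $x_0$ to $x_1$ changes only $\alpha_0$, so we may assume $\beta(x_0,x_1)=0$. Then $\beta(x_1,x_1)\ne0$. Closing the third leg of $g$ and attaching $\beta$ to the second gives, for any $c\in\KK$, the map
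\begin{equation}\label{eq:Pc}
 P_c\,x=\beta(x_0,x)(c\,x_0+\alpha_1x_1)+\alpha_2\,\beta(x_1,x)\,x_0.
\end{equation}
Each $P_c$ restricts to a bijection of $A$. As $c$ varies, $P_cx_0$ runs through all directions in $A$ except that of $x_0$.

\subsection{Ideals and sections}

In this subsection, $\cN$ is connected and has minimum degree at least three. An \emph{ideal} is a family $I$ of subspaces $I_h\subseteq V_h$ preserved by all transfer maps. Thus an output lies in $I$ as soon as one of the inputs does. The family $I^\perp$ given by $(I^\perp)_h=(I_{\bar h})^\perp$ is also an ideal. The \emph{section} $\cN_I$ is the network on the same graph with spaces $I_h/(I\cap I^\perp)_h$ and the induced forms and pairings.

\begin{lem}\label{lem:section}
If $\cN_I$ is wild, then so is $\cN$.
\end{lem}
\begin{proof}
Lift each tree gadget of $\cN_I$ to $\cN$ by lifting its vectors linearly to $I$. On inputs from $I$, the lift agrees with the original gadget.

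Let $(g,\beta)$ witness that $\cN_I$ is wild at the leg $h$. For generic $c$, the form $\beta(P_c\cdot,P_c\cdot)$ is non-degenerate on $A$ and non-zero at $(x_0,x_0)$. These conditions are open, so they also hold with some transfer map $P'$ in place of the limit gadget $P_c$. Let $P$ be a lift of $P'$. Its side inputs lie in $I$, so both $P$ and $P^T$ have their images in $I$. Hence $P$ induces a linear map $\iota\colon I_h/(I\cap I^\perp)_h\to I_h$. Lifting the gadgets that define $g$ and attaching $P$ to their three legs shows that $\iota^{\otimes3}g$ is a limit gadget of $\cN$. The lift of $\beta$ takes the value $\beta(P'x,P'x')$ at $(\iota x,\iota x')$. So $\iota$ is injective on $A$, and we have a matching pair for $\cN$.
\end{proof}

The counting argument in part (c) below is of the kind used for vanishing signatures \cite{CGW} and for the isotropic tractable families in \cite{CLX11,CLX13}.

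\begin{lem}\label{lem:values}\leavevmode
\begin{enumerate}[label=(\alph*),noitemsep]
\item The spans of all outputs form an ideal $I$, and $Z_\cN=Z_{\cN_I}$.
\item If an ideal $I$ satisfies $I\cap I^\perp=0$, then $Z_\cN=Z_{\cN_I}+Z_{\cN_{I^\perp}}$.
\item If an ideal $I$ satisfies $I\subseteq I^\perp$, then $Z_\cN=Z_{\cN_{I^\perp}}$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) The tensor $f_v$ lies in $\bigotimes_hI_{\bar h}$, where $h$ ranges over the legs of $v$. So the contraction only uses the pairings between $I_h$ and $I_{\bar h}$.

(b) We have $\dim I_h\le\dim I_{\bar h}$ for every $h$. Equality follows, so $V_h=I_h\oplus(I^\perp)_h$. A vertex form or a pairing vanishes if it has one input in $I$ and another in $I^\perp$. The result follows by connectivity.

(c) Choose decompositions $V_h=V_h^+\oplus V_h^0\oplus V_h^-$ with $V^+=I$ and $V^+\oplus V^0=I^\perp$, such that the pairings match $+$ with $-$ and $0$ with $0$. Expand $Z_\cN$ accordingly. In each term, there are equally many legs of types $+$ and $-$. In a non-zero term, a vertex with a leg of type $+$ has type $-$ on all its other legs, and there are at least two of these. So only the term in which every leg has type $0$ remains.
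\end{proof}

\section{Irreducible networks}

A network over $\KK$ is \emph{irreducible} if it is connected, has minimum degree at least three, has only prime forms, and has no proper non-zero ideal. Throughout this section, $\cN$ is irreducible. By Lemma~\ref{lem:values}(a), its forms are concise. All its spaces have dimension at least two.

\begin{dfn}
The network is \emph{split} if, for some $m\ge2$, each $V_h$ is a direct sum of $m$ non-zero subspaces with the following property. For each vertex form and each pairing, the summands of its argument spaces can be numbered so that it vanishes unless all inputs come from summands with the same number.

The network is a \emph{ribbon network} if each $V_h$ is a tensor product of two spaces, possibly of dimension one, such that each pairing is a tensor product of two pairings and each vertex form is $\tr(X_1\cdots X_d)$. Here the legs are suitably ordered and their inputs are viewed as rectangular matrices.
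\end{dfn}

If $\cN$ is split, a choice of one summand per leg that is consistent at all vertices and edges would be a proper ideal. So there is no such choice, and $Z_\cN=0$. The value of a ribbon network is a product of traces.

\subsection{Transfer maps of rank one}

For a family $Y$ of closed cones $Y_h\subseteq V_h$, let $\Phi(Y)_{\bar h}$ be the closure of the set of outputs at $h$ when all other inputs come from $Y$. A \emph{parametrisation} of a cone is a multilinear map whose image is dense in it. Call $Y$ \emph{admissible} if each $Y_h$ spans $V_h$ and has a parametrisation. Then each $Y_h$ is an irreducible variety, and $\Phi(Y)$ is admissible by conciseness.

Among admissible families with $\Phi(Y)\subseteq Y$, such as $Y=V$, fix one of least total dimension. Then $\Phi(Y)=Y$. A \emph{$Y$-map} is a transfer map with side inputs in $Y$. By conciseness, the $Y$-maps along any given walk have no common kernel, and their images span the target space.

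A walk from $\bar k$ to $h$ is a \emph{cut} if its side inputs can be chosen as polynomials in some parameters $w$ so that the transfer map is $x(w)\otimes y(w)$, where the pairs of directions of $x(w)$ and $y(w)$ form a dense subset of $\mathbb PY_h\times\mathbb PY_k$. The next lemma is an analogue of the theorem of Protasov and Voynov \cite{PV} on sets of non-negative matrices without positive products.

\begin{lem}\label{lem:cut}
If $\cN$ is not split, then it has a cut.
\end{lem}
\begin{proof}
\textbf{Part 1: some $Y$-map has rank one.} Let $r$ be the least rank of a non-zero $Y$-map. The images of the $Y$-maps of rank $r$ span an ideal, and hence span every $V_h$. Take a vertex $v$ with legs $1,\dots,d$. We can choose $Y$-maps $P_1,P_2$ of rank $r$ into $V_1,V_2$, and inputs from $Y$ at legs $4,\dots,d$, such that $f_v$ restricts to a non-zero form $\varphi$ on $\operatorname{im}P_1\times\operatorname{im}P_2\times V_3$.

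Let $\Psi$ parametrise $Y_3$. By minimality, the $r\times r$ matrix $\varphi(\cdot,\cdot,\Psi(u))$ is zero or invertible for each $u$. Varying one variable of $\Psi$ gives a linear space of such matrices. It has dimension at most one, because $\KK$ is algebraically closed. Two generic values of $u$ are connected by changing one variable at a time without making the matrix zero. So all these matrices are proportional, and $\varphi(a,b,z)=M(a,b)\phi(z)$. For a suitable $y$ in $Y$, the $Y$-map $z\mapsto\varphi(P_1z,P_2y,\cdot)$ now has rank one.

Let $X_h\subseteq Y_h$ be the union of the images of the rank-one $Y$-maps into $V_h$. The family $X$ spans each space and is preserved by $Y$-maps.

\textbf{Part 2: no $X_h$ lies in the union of two complementary proper subspaces.} Call a direct sum decomposition of $V_h$ into non-zero summands \emph{adapted} if $X_h$ lies in the union of the summands. Two adapted decompositions have an adapted common refinement. So there is a finest one, say with $m_h$ summands $V_h^j$.

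Consider a step from $h$ to $k$. Let $W^j$ be the subspace of $V_h$ that all $Y$-maps along this step send into $V_k^j$. The spaces $W^j$ are independent, as these maps have no common kernel. They cover $X_h$, because the images of a fixed $x\in X_h$ form an irreducible subset of $X_k$. They are non-zero, because the images of the maps span $V_k$. Thus $m_h\ge m_k$. Any leg can be reached from any other, so all $m_h$ equal some $m$. Each step therefore maps summands into summands according to a bijection. By linearity this holds for all side inputs.

Given two legs of a vertex, consider the output at a third leg. It vanishes unless the summands containing the two inputs are mapped to the same summand. So $f_v$ is a direct sum of $m$ blocks. By conciseness, the outputs of the blocks at $h$ span the summands of the decomposition dual to $(V_h^j)_j$. They also lie in distinct summands $V_{\bar h}^j$, so the decompositions of $V_h$ and $V_{\bar h}$ are dual. As $\cN$ is not split, $m=1$.

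\textbf{Part 3: a spanning family of rank-one maps.} For a walk $\omega$ and a vector $x$, let $\omega(x)$ be the closure of the set of images of $x$ under $Y$-maps along $\omega$. This is an irreducible cone. Fix $h$, and choose $x$ in $X$ and $\omega$ ending at $h$ so that $\Sigma_h=\omega(x)$ has the largest possible dimension.

Some $Y$-map is a non-zero tensor $x\otimes y$. Since $y$ generates the whole of $V$ as an ideal, we can join the $y$-ends of two copies through a $Y$-map to obtain $x\otimes x$. Extend both ends along $\omega$. This gives a walk $\pi_h$ from $\bar h$ to $h$ whose $Y$-maps include all tensors $Px\otimes P'x$, where $P,P'$ are $Y$-maps along $\omega$. The reversed walk has the same property.

Let $T$ be the span of $\Sigma_h$, and let $T'$ be the span of $X_{\bar h}\setminus T^\perp$. For $z\in X_{\bar h}\setminus T^\perp$ we have $\pi_h(z)\supseteq\Sigma_h$, so maximality gives
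\begin{equation}\label{eq:pi}
 \pi_h(z)=\Sigma_h.
\end{equation}
Hence every $Y$-map $Q$ along $\pi_h$ satisfies $QT'\subseteq T$, and likewise $Q^TT'\subseteq T$. If $z\in T'\cap T^\perp$, then $Qz$ is orthogonal to $T^\perp+T'=V_{\bar h}$ for every $Q$, so $z=0$. Now $X_{\bar h}\subseteq T'\cup T^\perp$ and $T'\ne0$, so Part~2 gives $T^\perp=0$. Thus the family $\Sigma$ is admissible, and \eqref{eq:pi} holds for all non-zero $z\in X_{\bar h}$.

\textbf{Part 4: $\Sigma=Y$.} Let $\overline X$ be the closure of $X$. The families $\Phi^n(\overline X)$ decrease, so they stabilise at some $Y'$. The cone $\Phi^n(\overline X)_h$ is obtained from the outputs of a complete tree of depth $n$. For large $n$, this tree contains the walk $\pi_h$, ending at its root. Hence \eqref{eq:pi} gives $Y'\subseteq\Sigma\subseteq\overline X\subseteq Y$. Applying $\Phi^n$ shows that $Y'=\Phi^n(\Sigma)$ for large $n$, so $Y'$ is admissible. By minimality, $Y'=\Sigma=Y$. Therefore $\pi_h$ is a cut.
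\end{proof}

\subsection{Layers}

A \emph{layering} consists of decompositions $V_h=\bigotimes_aV_a$ with $\dim V_a\ge2$, together with a factorisation $f_v=\bigotimes_\nu f_\nu$ at each vertex. The indices $a$ are called \emph{strands} over $h$. The indices $\nu$ are called \emph{nodes}, and they partition the strands over the legs of $v$. We require that the decompositions of $V_h$ and $V_{\bar h}$ be dual, with $a$ corresponding to $\bar a$, and that every $Y_h$ consist of product vectors. The trivial layering exists. Fix a layering that maximises the total number of strands and nodes.

Each $f_\nu$ is concise, so each node has at least two strands. By Lemma~\ref{lem:prime}(b), $Y_h$ is the set of products of vectors from spanning cones $Y_a\subseteq V_a$, each of which has a parametrisation. By discarding scalar factors, we can choose parametrisations $\Psi_a$ that are \emph{prime}, meaning prime as forms with one additional covector variable.

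The \emph{layer graph} has the nodes as vertices and the pairs $\{a,\bar a\}$ as edges. With the forms $f_\nu$, it is itself a network. Its connected components are the \emph{layers}.

\begin{lem}\label{lem:layers}
A node contains at most one strand over each leg. If prime parametrisations are placed at all boundary strands of a tree in the layer graph, then the resulting form is prime. If one boundary strand $a$ is left open, then the output is a prime parametrisation of $Y_{\bar a}$.
\end{lem}
\begin{proof}
First consider a single node $\nu$ at a vertex $v$, and suppose that $f_\nu((\Psi_c)_{c\in\nu})$ factorises non-trivially. Lemma~\ref{lem:prime}(c) gives $f_\nu=f'\otimes f''$, $V_c=V_c'\otimes V_c''$ and $\Psi_c=\Psi_c'\otimes\Psi_c''$.

Suppose both factors of some $V_c$ have dimension at least two, where $c$ lies over $h$. Then $Y_c$ consists of product vectors. The outputs of $f_v$ at $h$, on inputs from $Y$, are products over the old strands. They also factorise between the spaces belonging to $f'$ and the remaining spaces. So they are products over the common refinement of these two decompositions. Since $\Phi(Y)=Y$, the cone $Y_{\bar c}$ also consists of product vectors. We could thus split $c$ and $\bar c$, contradicting maximality.

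So each $V_c$ has a one-dimensional factor. As $\Psi_c$ is prime, that factor carries no variables. But then $f_\nu=f'\otimes f''$ splits the node, which again contradicts maximality. Hence $f_\nu((\Psi_c)_{c\in\nu})$ is prime.

If $\nu$ had several strands over one leg, its output on those strands would always be a product vector. By Lemma~\ref{lem:prime}(b), this contradicts what we have just proved. The identity $\Phi(Y)=Y$ now shows that the output of $\nu$ at $a$ parametrises $Y_{\bar a}$. It has no scalar factor, since $f_\nu((\Psi_c)_{c\in\nu})$ is prime. The statements for larger trees follow by induction.
\end{proof}

\subsection{Linking three inputs to one output}

Let $T$ be a tree in $\cN$. The copies of the nodes at its vertices form a forest, whose trees we call the \emph{components} of $T$. A component has at most one strand over each boundary leg.

Designate one boundary leg as the \emph{root} and some others as \emph{ports}. A strand $a$ over a port is \emph{linked} if there are components $C_0,\dots,C_n$ such that $C_0$ contains $a$, consecutive components meet a common boundary leg that is not a port, and $C_n$ meets the root. For a non-zero $x=\bigotimes_bx_b\in Y_h$, write
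\[
 V(x,a)=x_a\otimes\bigotimes_{b\ne a}V_b.
\]
The intersection of these spaces over all strands $a$ over $h$ is $\KK x$.

\begin{lem}\label{lem:link}
Let $a$ be a linked strand over a port $h$, and let $R(x)$ be the output at the root when the input at this port is $x$. The following holds for generic $x\in Y_h$. For every $x'\notin V(x,a)$, there are inputs from $Y$ at the other ports, and inputs at the remaining legs, such that $R(x)\wedge R(x')\ne0$.
\end{lem}
\begin{proof}
With $x$ at the port and parametrisations $\bigotimes_c\Psi_c$ at all other boundary legs, the tree evaluates to a product $\prod_CG_C$ over its components. For generic $x$, each $G_C$ is prime, by Lemmas~\ref{lem:layers} and~\ref{lem:prime}(a).

Let $G$ be the form given by the tree when the input at $h$ is a variable $\ell\in\operatorname{span}(x,x')$, the other ports carry parametrisations, and each remaining leg carries a single vector variable. By Lemma~\ref{lem:prime}(a), it suffices to show that $\ell$ and the root variable lie in the same prime factor of $G$.

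Suppose instead that $G=G'G''$, with $\ell$ in $G'$ and the root in $G''$. Substitute parametrisations at the legs that are not ports. All variables of one such leg lie on the same side of the factorisation. Setting $\ell=x$ shows that the same is true of all variables of one $G_C$. Following the components from $C_n$ back to $C_0$, we find that $G_{C_0}$ divides $G''$. It therefore divides the value of the tree at $\ell=x'$.

Let $\Theta_b$ be the output of the component containing the strand $b$ over $h$. We have shown that $G_{C_0}=\ang{x_a,\Theta_a}$ divides $\ang{x',\bigotimes_b\Theta_b}$. By multilinearity, the quotient does not involve the variables of $\Theta_a$. The images of the $\Theta_b$ span their spaces, so $x'\in V(x,a)$, a contradiction.
\end{proof}

Let $a$ and $b$ be strands over distinct legs of a vertex. There is a \emph{move} from $a$ to $\bar b$ if their nodes coincide, or if both nodes meet some third leg. A sequence of moves lies over a walk. Suppose a tree contains this walk, and the side legs of the walk are boundary legs that are not ports. Then the components of the first and last strands are joined by a chain of the kind used in the definition of linking.

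\begin{lem}\label{lem:three}
Suppose $\cN$ is not a ribbon network, and let $a$ be a strand over $h$. Then there is a rooted tree with three ports, all copies of $h$, in which all three copies of $a$ are linked.
\end{lem}
\begin{proof}
Let $\cR$ be the set of strands reachable from $a$ by moves. It suffices to find a rooted tree with three strands from $\cR$, over distinct non-root boundary legs, whose components all meet the root. We can then attach the three walks that lead from $a$ to these strands.

Steps within a layer are moves. If $\cR$ meets a layer that is not a cycle, it therefore contains every strand of that layer. Take a node of degree at least three in this layer, and a walk in the layer from it to another copy of itself. This gives a component with at least four boundary strands, and we are done.

Assume from now on that every layer meeting $\cR$ is a cycle. A strand in a cycle determines a periodic two-way infinite walk in $\cN$. Call two such strands over the same leg \emph{parallel} if these walks coincide. We claim:
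\begin{equation}\label{eq:reflect}
 \text{if $b\in\cR$ and $c$ lie over the same leg $k$, then $c$ is parallel to $b$ or $\bar c\in\cR$.}
\end{equation}
Let $b^-$ be the other strand in the node of $\bar b$, lying over the leg $i$. It precedes $b$ on its cycle, so $b^-\in\cR$. Suppose the node of $\bar c$ has a strand $e$ over a leg other than $i$ and $\bar k$. Then there is a move from $b^-$ to $\bar e$, using the third leg $\bar k$. So the layer of $c$ is a cycle, and following it from $\bar e$ leads to $\bar c$. Otherwise, the node of $\bar c$ has just one more strand $c^-$, which lies over $i$, and we repeat the argument with $b^-$ and $c^-$. If this process stops, then $\bar c\in\cR$ as before. If it never stops, then $c$ lies in a cycle and is parallel to $b$. This proves \eqref{eq:reflect}.

Let $E'$ be the set of edges of $\cN$ that lie under a strand of $\cR$. By \eqref{eq:reflect}, every layer with a strand over $E'$ is a cycle and lies entirely over $E'$. A vertex with legs both inside and outside $E'$ would therefore not be prime. So $E'$ contains all edges, and all layers are cycles.

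Suppose some leg carries three classes of parallel strands. Starting from any strand of $\cR$ over this edge, repeated use of \eqref{eq:reflect} puts all strands over both of its legs in $\cR$. Take this leg as the root. Follow three pairwise non-parallel strands from it for a common number of steps, large enough that the three walks are distinct. Their union is the required tree.

In the remaining case, merge the strands in each parallel class. Each leg now has at most two factors, and each $f_v$ is a product of perfect pairings between factors on distinct legs. Since $f_v$ is prime, these pairings form a path or a cycle through all legs of $v$. After adding one-dimensional factors where needed, $f_v$ is a trace form. So $\cN$ is a ribbon network, contrary to our assumption.
\end{proof}

\begin{lem}\label{lem:channel}
If $\cN$ is not split, then it has a cut whose transfer map has rank at least two for generic, unrestricted side inputs.
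\end{lem}
\begin{proof}
Suppose that some vertex has two legs such that no node meets both. By Lemma~\ref{lem:layers}, placing parametrisations at the other legs shows that the step through these two legs is a cut. Its generic rank is at least two by Lemma~\ref{lem:prime}(a).

Otherwise, any step from $h$ to $\bar k$ can be followed by a move from any strand $a$ over $h$. Indeed, the node of $a$ meets a second leg $l$, and if $l\ne k$ then some node meets both $l$ and $k$. Regard the cut from Lemma~\ref{lem:cut} as a tree with a port at one end and the root at the other. Every strand over the port is linked, so Lemma~\ref{lem:link} gives rank at least two.
\end{proof}

\subsection{The classification of irreducible networks}

\begin{thm}\label{thm:structure}
Every irreducible network over an algebraically closed field is split, a ribbon network, or wild.
\end{thm}
\begin{proof}
Suppose $\cN$ is neither split nor a ribbon network.

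\textbf{Part 1: perturbing a cut.} Take the cut from Lemma~\ref{lem:channel}, from $\bar k$ to $h$. Add $t$ times a new vector parameter to each side input, and include these parameters in $w$. The transfer map $M(w,t)\in V_h\otimes V_k$ has generic rank one at $t=0$ and generic rank at least two overall. Choose a matrix entry that is not identically zero at $t=0$. Subtract from $M$ the product of the column and the row through this entry, divided by the entry. This gives
\[
 M(w,t)=x(w,t)\otimes y(w,t)+t^rK(w)+O(t^{r+1})
\]
for some $r\ge1$, with coefficients that are regular on a dense open set of $w$. Here $K$ is not identically zero, but it vanishes in the chosen row and column.

Write $x=x(w,0)$ and $y=y(w,0)$. As a bilinear form on covectors, $K(w)$ is generically non-zero on $x^\perp\times y^\perp$. Since $x^\perp=\sum_aV(x,a)^\perp$, there are strands $a$ over $h$ and $b$ over $k$ such that
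\begin{equation}\label{eq:K}
 K(w)\text{ is non-zero on }V(x,a)^\perp\times V(y,b)^\perp
\end{equation}
for a dense set of $w$.

\textbf{Part 2: two ternary gadgets.} Apply Lemma~\ref{lem:three} to $a$ and to $b$. Let $R$ and $R'$ be the root outputs of the two trees, viewed as trilinear maps of the port inputs. Take three independent parameters $w_i$, with associated $x_i$, $y_i$ and $K_i$. Define
\[
 D_1(z)=R(x_1,x_2,x_3)\wedge R(z,x_2,x_3).
\]
Define $D_2,D_3$ similarly at the other ports, and $D_i'$ using $R'$ and the $y_i$. We claim that the $w_i$ and the other inputs of the trees can be chosen so that
\begin{equation}\label{eq:open}
 (D_i\otimes D_i')K_i\ne0\qquad(i=1,2,3).
\end{equation}
These are open conditions on an irreducible parameter space, so it suffices to satisfy each separately. For $i=1$, fix a generic $w_1$ satisfying \eqref{eq:K}. Let $x_2,x_3$ vary in $Y_h$, and let the non-port inputs vary freely. By Lemma~\ref{lem:link}, the common kernel of the maps $D_1$ lies in $V(x_1,a)$. So their coordinate functionals span a space containing $V(x_1,a)^\perp$. The corresponding statement holds for $D_1'$. Because the walk is a cut, $x_2,y_2,x_3,y_3$ vary independently over dense sets of directions. The claim now follows from \eqref{eq:K}.

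Fix parameters satisfying \eqref{eq:open}. Choose generic covectors $\xi$ and $\xi'$ that annihilate $R(x_1,x_2,x_3)$ and $R'(y_1,y_2,y_3)$ respectively, and put $\gamma=\xi'R'$. Let $\phi_i$ be the functional obtained from $\xi R$ by fixing the other two ports to their $x_j$. Let $\psi_i$ be obtained in the same way from $\gamma$ and the $y_j$. By \eqref{eq:open}, the vectors $z_i=K_i(\phi_i,\cdot)\in V_k$ satisfy
\[
 \psi_i(z_i)\ne0,\qquad\text{whereas}\qquad\psi_i(y_i)=\gamma(y_1,y_2,y_3)=0.
\]
In particular, each $A_i=\operatorname{span}(y_i,z_i)$ is a plane.

\textbf{Part 3: a matching pair.} Since $R(x_1,x_2,x_3)\ne0$, there is a polynomial covector $\xi(t)$ with $\xi(0)=\xi$ that annihilates $R(x(w_1,t),x(w_2,t),x(w_3,t))$ modulo $t^{r+1}$. Attach $M(w_i,t)$ to the $i$th port of $\xi(t)R$. The result is $t^rg_0+O(t^{r+1})$, where
\[
 g_0=z_1y_2y_3+y_1z_2y_3+y_1y_2z_3.
\]
It remains to move the three legs into one plane. Let $\{i,j,l\}=\{1,2,3\}$. Closing leg $l$ of $g_0$ suitably gives $z_iy_j+y_iz_j$. Contract its leg $j$ with port $j$ of $\gamma$, and place $y_i$ at port $i$. This gives a limit gadget $Q_{il}\colon V_k\to A_i$ with
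\[
 Q_{il}y_l=\psi_j(z_j)\,y_i,\qquad Q_{il}z_l\in\psi_l(z_l)\,z_i+\KK y_i.
\]
Thus $g=(\mathrm{id}\otimes Q_{12}\otimes Q_{13})g_0$ is a matching tensor on $A_1$ with ground vector $y_1$. Finally, let $\beta_s(z,z')=\gamma(z,Q_{21}z',y_3+sz_3)$. This form is non-degenerate on $A_1$ for $s=0$, and $\beta_s(y_1,y_1)\ne0$ for $s\ne0$. For generic $s$, the limit gadgets $g$ and $\beta_s$ form a matching pair, so $\cN$ is wild.
\end{proof}

\section{Conservative holant on arbitrary finite domains}

Lemma~\ref{lem:values} and Theorem~\ref{thm:structure} suggest an algorithm for tame instances. To control the size of the numbers that arise, we will run it modulo small primes. We therefore begin by showing that tameness survives reduction.

\subsection{Tameness under reduction}

\begin{lem}\label{lem:stability}
Let $\cO$ be a valuation ring of $\KK$. Suppose that $g$ and $\beta$ are functions on $D$ with values in $\cO$, whose reductions to the residue field form a matching pair. Then $\{g,\beta\}$ is wild over $\KK$.
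\end{lem}
\begin{proof}
Let $g^*$ be obtained by attaching $\beta$, by its first argument, to each leg of $g$. The reductions of $g$ and $g^*$ are matching tensors on planes $A$ and $B$. These planes have dual bases $x_0,x_1$ and $y_0,y_1$, where $x_0$ and $y_0$ are the ground vectors. Let $\Theta$ be the network with two vertices $g$ and $g^*$, joined by three edges. It suffices to show that $\Theta$ is wild.

Put $A_h=A$ for the legs of $g^*$ and $A_h=B$ for the legs of $g$. In the reduction of $\Theta$, a step from $h$ to $k$ kills $A_{\bar h}^\perp$ and has image in $A_k$. As its side input ranges over the appropriate plane, its matrix on $A_h$ ranges over the span of the matrix unit $e_{00}$ and an invertible antidiagonal matrix. So the transfer maps along a closed walk of length two span $\operatorname{End}(A_h)$, and one of them is invertible on $A_h$.

The \emph{reduction} of a subspace $U\subseteq\KK^D$ is the image of $U\cap\cO^D$ over the residue field. It has the same dimension as $U$. Call a family of subspaces \emph{large} if its reduction contains $A_h$ at every leg $h$. Start with $U_h=\KK^D$ and $\cN=\Theta$. While $\cN$ has a proper ideal whose preimage in $U$ is large, replace $U$ by this preimage and $\cN$ by the corresponding section. The spaces of $\cN$ are always $U_h/(U_h\cap U_{\bar h}^\perp)$. By Lemma~\ref{lem:section}, it suffices to show that the final network $\cN$ is wild.

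For each $h$, choose a transfer map $E_h$ along a closed walk of length two, with integral side inputs in $U$, whose reduction is invertible on $A_h$. We may take $E_{\bar h}=E_h^T$. Exactly two eigenvalues of $E_h$, counted with multiplicity, are units of $\cO$. Let $\epsilon_h$ be the spectral projection for these two, and let $L_h$ be its image. The two corresponding factors of the characteristic polynomial have unit resultant. So $\epsilon_h$ is a polynomial in $E_h$ over $\cO$, and it reduces to the projection onto $A_h$ along $A_{\bar h}^\perp$.

It follows that $L_h$ has reduction $A_h$ and that $L_h=\epsilon_hU_h\subseteq U_h$. The planes $L_h$ and $L_{\bar h}$ are perfectly paired, so they embed in the spaces of $\cN$. The following statements hold because they hold after reduction.
\begin{enumerate}[label=(\roman*),noitemsep]
\item Both vertex forms are prime when restricted to the planes $L_h$.
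\item The maps $\epsilon_hP\epsilon_h$ span $\operatorname{End}(L_h)$, where $P$ ranges over the transfer maps along the walk of $E_h$ with side inputs in $U$.
\end{enumerate}

\emph{The network $\cN$ is irreducible.} Its forms are prime by (i). Let $I$ be a proper non-zero ideal and fix $h$. If $\epsilon_hI_h\ne0$, then $L_h\subseteq I_h$ by (ii). Otherwise $L_{\bar h}\subseteq(I^\perp)_{\bar h}$. In either case, the preimage of a proper ideal has a reduction containing one of the planes $A_k$. Applying steps that are invertible on these planes shows that this preimage is large. This contradicts the choice of $\cN$.

\emph{It is not split.} Otherwise $E_h$ permutes the $m$ summands. The projection $\epsilon_h$ is a polynomial in $E_h^{m!}$, so it preserves each summand. If $L_h$ met two summands, then the maps in (ii), which all induce the same permutation, would span a space of dimension at most two. So each $L_h$ lies in one summand. These summands are consistent at vertices by (i), and at edges by the perfect pairings. This contradicts irreducibility.

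\emph{It is not a ribbon network.} Otherwise every step is a tensor product of two maps, possibly exchanging the factors. So $E_h^2=E'\otimes E''$ in $\cN$. The eigenvalues of least valuation of $E'\otimes E''$ are the products of those of $E'$ and $E''$. Hence $L_h=L'\otimes L''$, with one factor of dimension one. On the planes $L_h$, a vertex form is therefore
\[
 \tr(a_1b_1^T\,a_2b_2^T\,a_3b_3^T)=(b_1^Ta_2)(b_2^Ta_3)(b_3^Ta_1),
\]
where, for each $i$, one of $a_i,b_i$ is fixed. This form is not prime, contradicting (i).

By Theorem~\ref{thm:structure}, $\cN$ is wild.
\end{proof}

\begin{lem}\label{lem:modp}
Let $\cF$ be tame, with values in a valuation ring $\cO$ of $\AA$ whose residue field is $\overline\FF_p$. Then the reduction of $\cF$ is tame.
\end{lem}
\begin{proof}
Suppose the reduction is wild, and lift the vectors and scalars in its witnessing gadgets to $\cO$. The limit gadget lifts to a tensor polynomial $\Gamma(t)$ whose coefficients of degree below $r$ have positive valuation. The value group is divisible. So we can choose a non-zero $t$ of positive valuation such that $t^r$ has smaller valuation than all these coefficients. Then $t^{-r}\Gamma(t)$ is an integral tree gadget that reduces to the matching tensor. By Lemma~\ref{lem:stability}, $\cF$ is wild.
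\end{proof}

The next proof uses closed invariant sets as certificates, as is done in program analysis \cite{HOPW}.

\begin{prop}\label{prop:decidable}
It is decidable whether a finite set $\cF$ of $\AA$-valued functions is wild.
\end{prop}
\begin{proof}
Witnesses of wildness can be enumerated and checked. We show that tameness also has checkable witnesses. These are closed cones $C_2$ of binary and $C_3$ of ternary functions such that:
\begin{itemize}[noitemsep]
\item they contain all functions of these arities obtained from a member of $\cF$ by attaching unary functions and permuting arguments;
\item they are preserved by attaching a member of $C_2$ to one leg; and
\item $C_3\times C_2$ contains no matching pair.
\end{itemize}
These conditions can be checked by quantifier elimination. Such cones contain all binary and ternary limit gadgets, so their existence implies tameness.

Conversely, the closures of the sets of binary and ternary tree gadgets satisfy the first two conditions. Suppose they contain a matching pair $(g,\beta)$. By openness, we may assume that $\beta$ is a tree gadget. Let $C$ be an irreducible component of $C_3$ containing $g$, let $\KK$ be the algebraic closure of its function field, and let $\tilde g$ be its generic point. Evaluation at $g$ extends to a valuation ring of $\KK$ with residue field $\AA$, under which $\tilde g$ reduces to $g$. So $\{\tilde g,\beta\}$ is wild by Lemma~\ref{lem:stability}.

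Fix the trees and the degrees of the polynomials in a witness. The set of $g'\in C$ for which $\{g',\beta\}$ has a witness of this shape is constructible and contains the generic point. It therefore contains a dense open subset of $C$. Tree gadgets are dense in $C$, so $\cF$ is wild.
\end{proof}

\subsection{Evaluating tame instances}

A network over a finite field is called tame if it is tame over the algebraic closure.

\begin{lem}\label{lem:algorithm}
Fix $q$ and $\Delta$. Given a tame network $\cN$ over a finite field $\FF$, with dimensions at most $q$ and degrees at most $\Delta$, one can compute $Z_\cN$ in time polynomial in $|\FF|$ and the size of $\cN$.
\end{lem}
\begin{proof}
Treat connected components separately, and always apply the first rule that is available.
\begin{enumerate}
\item If a space or a form is zero, return zero. Evaluate a component consisting of one vertex of degree at most two directly.
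\item If a form is not prime, replace its vertex by two vertices carrying its factors.
\item If a vertex has degree at most two, contract it into a neighbour along one edge.
\item If a form is not concise, pass to the section in Lemma~\ref{lem:values}(a).
\item If there is a proper non-zero ideal over an extension of degree at most $q$, pass to that extension and take a minimal non-zero ideal $I$. Then $I\cap I^\perp$ is $0$ or $I$. Recurse using Lemma~\ref{lem:values}(b) or (c).
\item If the component is a ribbon network, evaluate it as a product of traces. Otherwise return zero.
\end{enumerate}

Rules 2 and 3 preserve tameness, because tree gadgets of the new network are tree gadgets of the old one. Rules 4 and 5 preserve it by Lemma~\ref{lem:section}. Ideals are the submodules of $\bigoplus_hV_h$ under the algebra generated by the transfer maps and the projections onto the $V_h$. If this module is simple, its endomorphisms form a field extension of degree at most $q$. Either this degree is one and the module is absolutely simple, or the module becomes reducible over that extension. So a network that reaches rule 6 is irreducible over the algebraic closure. By Theorem~\ref{thm:structure}, it is a ribbon network or it is split, and in the second case its value is zero. This proves correctness.

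No rule increases the maximum degree or dimension. Rule 3 removes an edge, rule 4 lowers the total dimension, and rule 2 can be applied only linearly often between these. In rule 5, conciseness implies that $I$ and $I^\perp$ are non-zero at every leg. Thus every dimension drops, and the recursion has depth at most $q$. The total size at each depth is at most $2^q$ times the original size, and all fields have bounded degree over $\FF$. A minimal ideal is found by computing the ideal generated by each vector of each $V_h$.

It remains to implement rule 6. The presentations of one form as $\tr(X_1\cdots X_d)$ are the solutions of polynomial systems of bounded size. By elimination, if a presentation exists then one exists over an extension of bounded degree, and exhaustive search finds it. Any presentation will do, for the following reason. If $X_i$ is fixed, the sum of the ranks of the remaining form at its individual legs is a strictly increasing function of the rank of $X_i$. So the form determines the set of rank-one matrices at each leg. Through its maximal linear subspaces, this set determines the two tensor factors up to order and changes of basis. We therefore only need to check that each pairing factorises in the presentations found, and then multiply matrices along the resulting closed curves.
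\end{proof}

\subsection{The power of wild holant clones}

We now work over $\AA$, with $V=\AA^D$.

\begin{lem}\label{lem:universal}
Let $(g,\beta)$ be a matching pair on a plane $A$. Then $\hc{g,\beta,\cU}$ contains $A^{\otimes n}$ for every $n$. It also contains a binary function $\delta$ such that $\delta(a_i,a_j)$ is the identity matrix for some basis $a_0,a_1$ of $A$.
\end{lem}
\begin{proof}
Using \eqref{eq:Pc}, put $\beta'(x,x')=\beta(P_0x,P_cx')$. The value $\beta'(x_0,x_1)$ does not depend on $c$, while $\beta'(x_1,x_0)$ is an affine function of $c$ with non-zero slope $\alpha_2\beta(x_1,x_1)\beta(x_0,x_0)^2$. So we can choose $c$ such that $\beta'$ is symmetric and non-degenerate on $A$. For generic $d$, the form $\delta=\beta'(P_d\cdot,P_d\cdot)$ has both these properties and satisfies $\delta(x_0,x_0)\ne0$. Let $a_0,a_1$ be an orthonormal basis for it. In this basis, $g$ is a prime Boolean function $f$.

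Closing the first leg of $g$ with a covector $\xi$ gives a $2\times2$ matrix whose determinant is a non-zero constant times $\xi(x_0)^2$. In particular, $g$ determines its ground vector up to scaling. For a prime sum of two product tensors, the corresponding determinant has two distinct linear factors. This excludes the first exception in Theorem~\ref{thm:BG}. In the second exception, the ground vector is proportional to $(1,\pm i)$, which contradicts $\delta(x_0,x_0)\ne0$.

So every Boolean function is realised by a gadget over $f$ and unary functions. Replace $f$ by $g$, replace each unary function by the corresponding vector in $A$, and place $\delta$ on each internal edge. This realises the corresponding tensor in $A^{\otimes n}$.
\end{proof}

Thus, if $\cF$ is wild, every tensor over $A$ is a Euclidean limit of members of $\hc{\cF,\cU}$. For a reduction we need limits that converge quickly and use only finitely many unary functions, in the spirit of the efficient functional clones of \cite{BDGJM}.

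\begin{lem}\label{lem:efficient}
If $\cF$ is wild, then there are a finite set $S\subseteq\cU$, a constant $\eta<1$, and a matching pair $(g',\beta')$ with the following properties. The function $\beta'$ lies in $\hc{\cF,S}$. For every $n$, one can construct in polynomial time a gadget of size $O(n)$ over $\cF\cup S$ that realises $g'+O(\eta^n)$.
\end{lem}
\begin{proof}
Apply Lemma~\ref{lem:universal} to a witness of wildness, and put $b_i=\delta(a_i,\cdot)$. The following tensors are Euclidean limits of members of $\hc{\cF,\cU}$:
\begin{itemize}[noitemsep]
\item the linear map $a_0\otimes b_0+\frac12a_1\otimes b_1$;
\item the trilinear map $a_0\otimes b_0b_0b_0+a_1\otimes(b_1b_0b_0+b_0b_1b_0+b_0b_0b_1)$;
\item the bilinear form $a_0a_0+a_1a_1$ on covectors.
\end{itemize}
Choose sufficiently close members $E$, $\Gamma$ and $\beta'$ of the clone. Then $E$ has simple eigenvalues $\mu_0$ and $\mu_1$ near $1$ and $\frac12$, and its other eigenvalues are near $0$. The two simple eigenvalues have algebraic right and left eigenvectors $a_i'$ and $b_i'$ near $a_i$ and $b_i$, normalised by $b_i'(a_i')=1$.

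Choose an algebraic covector $\xi$ near $b_1$ that annihilates $\Gamma(a_0',a_0',a_0')$, and put $\gamma=\xi\Gamma$. Then $\gamma(a_0',a_0',a_0')=0$, while replacing any one argument by $a_1'$ gives a value near $1$. Expanding $E^n$ shows that
\[
 (\mu_0^2\mu_1)^{-n}\,\gamma(E^n\cdot,E^n\cdot,E^n\cdot)=g'+O(\eta^n)
\]
for some $\eta<1$, where $g'$ is a matching tensor on $\operatorname{span}(b_0',b_1')$ with ground vector $b_0'$. The matrix $\beta'(b_i',b_j')$ is close to the identity, so $(g',\beta')$ is a matching pair. Let $S$ contain the unary functions used to realise $E$, $\gamma$, $\beta'$ and the constant $(\mu_0^2\mu_1)^{-1}$.
\end{proof}

\subsection{The approximation dichotomy}

\begin{thm}\label{thm:main}
Let $D$ be a finite domain, and let $\cF$ be a finite set of $\AA$-valued functions on $D$.
\begin{enumerate}
\item If $\cF$ is tame, then $\hol(\cF\cup S)$ is computable in polynomial time for every finite $S\subseteq\cU$.
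\item If $\cF$ is wild, then there is a finite $S\subseteq\cU$ such that $\HN(\cF\cup S;\kappa)$ is \numP-hard for every $\kappa\ge1$ and $\HA(\cF\cup S;\rho)$ is \numP-hard for every $0\le\rho<\pi/2$. In particular, $\hol(\cF\cup S)$ is \numP-hard.
\end{enumerate}
It is decidable which case holds.
\end{thm}
\begin{proof}
Decidability is Proposition~\ref{prop:decidable}.

\textbf{Case 1}: Suppose $\cF$ is tame. After scaling, all values of the functions in $\cF\cup S$ lie in $\mathbb Z[\theta]$ for an algebraic integer $\theta$, say of degree $s$. An instance of size $n$ has value $\sum_{j<s}z_j\theta^j$, where the integers $z_j$ have $O(n)$ bits.

Let $p$ be a prime not dividing the discriminant of $\theta$. There are $s$ homomorphisms $\mathbb Z[\theta]\to\overline\FF_p$, and their images have size at most $p^s$. Each extends to a valuation ring of $\AA$. By Lemma~\ref{lem:modp}, each maps the instance to a tame network, whose value can be computed by Lemma~\ref{lem:algorithm}. These $s$ values determine the $z_j$ modulo $p$ by interpolation. We do this for the first $O(n)$ such primes, which are polynomially bounded, and recover the $z_j$ by the Chinese remainder theorem.

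\textbf{Case 2}: Suppose $\cF$ is wild, and take $S$ and $(g',\beta')$ from Lemma~\ref{lem:efficient}. Let $G$ be a graph of maximum degree at most three with $m$ vertices. Then $Z_G$ is the holant of a Boolean signature grid of size $O(m)$. At each vertex, place an equality function whose all-ones input has weight $-1$, and subdivide each edge by the binary NAND function. (We may assume that $G$ has no isolated vertex, as otherwise $Z_G=0$.)

Apply Lemma~\ref{lem:universal} to $(g',\beta')$. Replace these finitely many Boolean functions by their copies on the plane of $g'$, and place $\delta$ on every edge. After enlarging $S$ by a fixed finite set, this gives a signature grid of size $O(m)$ over $\cF\cup S\cup\{g'\}$ with value exactly $Z_G$.

Now replace each copy of $g'$ by its $n$th approximation. This changes the value by at most $c^m\eta^n$ for a constant $c$. The number $Z_G$ is an integer. So for any fixed $\varepsilon>0$, some $n=O(m)$ gives a signature grid $\Omega$ over $\cF\cup S$ with
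\[
 |Z_\Omega/Z_G-1|\le\varepsilon\qquad\text{whenever }Z_G\ne0.
\]
If $\rho<\pi/2$ and $\varepsilon$ is small enough, an answer to $\HA(\cF\cup S;\rho)$ determines the sign of $Z_G$, and hence its argument. For the norm, apply the construction with $\varepsilon=\frac12$ to $k$ disjoint copies of $G$. An answer to $\HN(\cF\cup S;\kappa)$ then determines $|Z_G|$ within a factor of $(2\kappa)^{1/k}$, which is less than $1.01$ for a large constant $k$. Both problems are therefore \numP-hard by Theorem~\ref{thm:IS}.
\end{proof}

\end{document}
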